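# Concentration on closed geodesics for every small ε

Claude

*Autonomous unpublished manuscript*

**Abstract.** Without symmetry, solutions of $-\varepsilon^2\Delta u+Vu=u^p$ concentrating along a closed curve with the ground-state profile have been constructed only for nondegenerate curves, and only for $\varepsilon$ away from a sequence of resonances. We construct them for every small $\varepsilon$. We also allow degenerate geodesics and coupling to a Maxwell–Proca field. Two consequences need no genericity assumption.

- The Neumann problem has such solutions on every smooth bounded domain in $\mathbb R^2$ or $\mathbb R^3$, for every $p>1$.
- The Klein–Gordon–Maxwell–Proca system has such solutions on every closed 3-manifold other than $S^3$, for every metric, every admissible potential, and every critical or supercritical exponent.

## 1. Introduction

Let $m\ge2$, $N=m-1$ and
$$1<p<p_*:=\tfrac{m+1}{m-3}\qquad(p_*=\infty\text{ if }m\le3).$$
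For $m\ge3$ this range contains the Sobolev exponent $p_S=\frac{m+2}{m-2}$. For $m=2$ put $p_S=\infty$. All data are smooth. We seek positive solutions of three problems.

**(KG)** On a closed connected Riemannian $m$-manifold $(M,g)$,
$$-\varepsilon^2\Delta u+\alpha u=u^p+\omega^2(qv-1)^2u,\qquad -\Delta v+(1+q^2u^2)v=qu^2 .$$
Here $q>0$ and $V:=\alpha-\omega^2>0$. If $m=2$ we assume $\omega=0$. For $\omega=0$ the first equation is the nonlinear Schrödinger equation on $M$.

**(S)** On $M=\mathbb R^m$: $-\varepsilon^2\Delta u+Vu=u^p$, $u\in H^1$, where $0<\inf V\le\sup V<\infty$.

**(N)** On a bounded domain $\Omega\subset\mathbb R^m$: $-\varepsilon^2\Delta u+u=u^p$, with zero Neumann data.

In (KG) and (S) put $\Sigma=M$. In (N) put $M=\overline\Omega$ and $V=1$, and let $\Sigma$ be a component of $\partial\Omega$. Set
$$\sigma=\tfrac{p+1}{p-1}-\tfrac N2>0,\qquad \kappa=\sigma-\tfrac12,\qquad \hat g=V^{2\sigma}g|_\Sigma .$$
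Let $w$ be the positive radial decaying solution of $-\Delta w+w=w^p$ in $\mathbb R^N$.

### Known results

For (KG) with $\omega\neq0$, point concentration is known for subcritical $p$ [13]. Clapp, Ghimenti and Micheletti [7] obtained supercritical solutions concentrating on submanifolds. They require a warped product or a harmonic morphism, with $\alpha$ constant on the fibres, which reduces the problem to point concentration. (Their exponent is our $p+1$.)

For the Schrödinger equation, Ambrosetti, Malchiodi and Ni [2] conjectured concentration on nondegenerate weighted minimal submanifolds. This was proved by del Pino, Kowalczyk and Wei [10] for plane curves, by Wang, Wei and Yang [24] for hypersurfaces, and by Mahmoudi, Sánchez and Yao [19] in general, also on closed manifolds.

For (N), higher-dimensional concentration was conjectured by Ni [22]. It was proved by Malchiodi and Montenegro [21] for boundary components, and by Malchiodi [20] and Mahmoudi and Malchiodi [18] for nondegenerate minimal submanifolds of the boundary.

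All these nonsymmetric results hold only along a sequence $\varepsilon_j\to0$, or under a gap condition such as $|\varepsilon^2j^2-\mu_0|\ge c\varepsilon$ for all integers $j$. The reason is that eigenvalues of the linearized operator cross zero infinitely often as $\varepsilon\to0$. Chains of widely separated spikes, as in [4], avoid this, but they need subcritical $p$ and have a different profile.

### New results

Let $\mathcal K$ be a compact set of simple closed curves in $\Sigma$. We say that the problem **concentrates on $\mathcal K$ for all small $\varepsilon$** if the following holds. For every sufficiently small $\varepsilon>0$ there are a positive solution $u_\varepsilon$ and a simple closed curve $\Gamma_\varepsilon\subset\Sigma$ such that, as $\varepsilon\to0$,
$$\operatorname{dist}_{C^2}(\Gamma_\varepsilon,\mathcal K)\to0,\qquad \sup_M\Big|u_\varepsilon-V^{\frac1{p-1}}\,w\big(\sqrt V\,d(\cdot,\Gamma_\varepsilon)/\varepsilon\big)\Big|\to0. \tag{1.1}$$

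**Theorem 1.** Each of (KG), (S), (N) concentrates on $\mathcal K$ for all small $\varepsilon$ in each of the following cases.

* **(A)** $\Sigma$ is compact and not simply connected, $\mathcal K$ is the set of shortest noncontractible loops of $\hat g$, and either $V$ is constant or $p\ge p_S$.
* **(B)** $\Sigma$ is a 2-sphere with any metric, $V$ is constant, and $\mathcal K$ is the set of simple closed geodesics of the min-max length $\ell_*$ defined in §4.
* **(C)** $\mathcal K=\{\Gamma\}$, where $\Gamma$ is a nondegenerate simple closed geodesic of $\hat g$ satisfying the twist condition (3.3).

The twist condition does not involve $\varepsilon$. It holds automatically if $V$ is constant, if $p=p_S$, or if $p>p_S$ and $\Gamma$ is stable. In general it is open, and it can be achieved by an arbitrarily small change of $V$ alone or of $g$ alone (Lemma 5).

**Corollary 2.**

1. On every smooth bounded domain in $\mathbb R^2$ or $\mathbb R^3$, and for every $p>1$, problem (N) concentrates on closed boundary geodesics for all small $\varepsilon$.
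2. Let $m\geq3$, $\pi_1(M)\neq0$ and $p_S\le p<p_*$. Then (KG) concentrates on closed geodesics of $\hat g$ for all small $\varepsilon$, for every $g$ and every $\alpha>\omega^2$. This covers every closed 3-manifold except $S^3$, with every $p\ge5$.
3. For any closed $M$ with $m\ge3$, any $\alpha>\omega^2$ and any $1<p<p_*$, the same holds for a $C^\infty$-open and dense set of metrics.

Case (C) also removes the gap condition from [10], and from the one-dimensional case of [19], for constant and for generic potentials. In part 1 with $m=3$ and $p>5$, even the existence of a nonconstant solution for all small $\varepsilon$ was, to my knowledge, known only under symmetry assumptions, as in [16].

The theorem concerns curves only. I do not treat concentration sets of higher dimension or arbitrary metrics on $S^3$, and I do not know whether the twist condition in (C) can always be omitted.

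### Method

The resonant mode is the one along which Dancer's periodic solutions [8] bifurcate from $w$. We switch this mode on, by placing about $1/\varepsilon$ periods of a small-amplitude Dancer solution along the curve. The result behaves like an elastic string, as in Whitham's modulation theory [25]. It has no resonances, provided the period varies with the amplitude. We prove that the period always varies (Theorem 3). At the end, the amplitude is sent to zero slowly.

Dancer's solutions were used as building blocks in [9]. A geometric precedent is Ma's construction of Delaunay-type surfaces along a nondegenerate closed geodesic [17].

Below, $\mathbb T=\mathbb R/\mathbb Z$ and $f(u)=u_+^p$.

## 2. Dancer's solutions

We use the following standard facts ([15]; see also [19, §3.1]).

- $w\asymp(1+|z|)^{-(N-1)/2}e^{-|z|}$.
- $L=-\Delta+1-pw^{p-1}$ has exactly one negative eigenvalue $-\lambda$. Its eigenfunction $Z>0$ is radial, and $Z/w$ decays exponentially.
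- $\ker L$ is spanned by the $\partial_iw$. The remaining spectrum is positive and bounded away from $0$.

Put $T_0=2\pi/\sqrt\lambda$ and consider
$$-T^{-2}D_{\theta\theta}-\Delta_zD+D=D^p\quad\text{on }\mathbb T\times\mathbb R^N. \tag{2.1}$$
In the variable $t=T\theta$, solutions are $T$-periodic solutions of $-\Delta D+D=D^p$ on $\mathbb R^m$.

Let $\mathcal B_s$ be the space of continuous functions, even in $\theta$ and radial in $z$, with norm $\sup|u|/w^s$. The map $u\mapsto u^p$ is analytic from $\mathcal O=\{u\in\mathcal B_1:\inf u/w>0\}$ to $\mathcal B_p$.

The operator $G_T=(1-T^{-2}\partial_\theta^2-\Delta_z)^{-1}$ maps $\mathcal B_p$ to $\mathcal B_1$, because $G_Tw^p=w$. It is analytic in $T$ by the heat-kernel formula. It is also compact. Indeed, for $1<p'<p$ the barrier $Cw-w^{p'}$ gives $G_Tw^{p'}\le C'w$. So sources in $\{|z|>R\}$ contribute $o(1)$ to the operator norm as $R\to\infty$. The remaining part is compact by local estimates and the maximum principle.

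The Crandall–Rabinowitz theorem, applied to $D=G_T(D^p)$, gives Dancer's analytic branch
$$D_a=w+aZ\cos2\pi\theta+O(a^2)\ \text{ in }\mathcal B_1,\qquad T_a=T_0+O(a^2).$$
Replacing $a$ by $-a$ shifts $\theta$ by $\frac12$. Define the action, energy and tension of one cell by
$$J=\int_0^T\!\!\!\int D_t^2,\qquad e=\int_0^T\!\!\!\int\Big(\tfrac12|\nabla D|^2+\tfrac12D^2-\tfrac{D^{p+1}}{p+1}\Big),\qquad h=\frac{e-J}T .$$
These are even in $a$, and $J=c_0a^2+O(a^4)$ with $c_0>0$. Hence $T,e,h$ are analytic functions of $J$ near $0$, and $h(0)>0$ is the energy of $w$. Since $D$ is a critical point of the energy at fixed $T$, we have $de=h\,dT$. Together with $e=Th+J$ this gives
$$h'(J)=-1/T(J). \tag{2.2}$$

**Theorem 3.** For every $1<p<p_*$, the function $T(J)$ is not constant. If $p\ge p_S$, then $T'(0)<0$.

For $N=1$, where $w$ and $Z$ are explicit, this bifurcation is analysed in [1].

*Proof for $p\ge p_S$.* On $(\mathbb R/T_0\mathbb Z)\times\mathbb R^N$, the operator $\mathcal L_0=-\partial_t^2+L$ has Morse index one. Its kernel has dimension $m+1$ and consists of the functions
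$$\psi=bZ\cos2\pi(t/T_0+\theta_0)+\xi\cdot\nabla w .$$
Such a $\psi$ is the velocity at $\tau=0$ of $u_\tau=D_{b\tau}(t/T_0+\theta_0,z+\tau\xi)$. Let $\phi=\partial_\tau^2u_\tau|_{\tau=0}$. Differentiating (2.1) twice gives $\mathcal L_0\phi=H:=f''(w)\psi^2$. Differentiating three times and pairing with $\psi$ gives
$$-\frac{6b^2}{T_0}\,\partial_a^2T_a\big|_{a=0}\int\psi_t^2=Q(\psi):=3\int H\phi+\int f'''(w)\psi^4 .$$
It therefore suffices to find one $\psi$ with $Q(\psi)>0$.

Let $B=\int w^{p+1}$, and let $\mathbb E$ be the mean with respect to $w^{p+1}/B$. Write $\psi=w\varphi$, normalize $\mathbb E\varphi^2=1$, and put $\Theta=\mathbb E\varphi^4$. Then $-\operatorname{div}(w^2\nabla\varphi)=(p-1)w^{p+1}\varphi$. Testing with $\varphi^3$ gives
$$\int w^2|\nabla(\varphi^2)|^2=\tfrac43(p-1)B\Theta .$$
For $\phi_1=w(\varphi^2-1)$ we obtain
$$\langle\mathcal L_0w,w\rangle=-(p-1)B,\qquad\langle\mathcal L_0w,\phi_1\rangle=0,\qquad\langle\mathcal L_0\phi_1,\phi_1\rangle=(p-1)B\,\tfrac{\Theta+3}3,$$
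$$\langle H,w\rangle=p(p-1)B,\qquad\langle H,\phi_1\rangle=p(p-1)B(\Theta-1).$$
Because the index is one, $\mathcal L_0\ge0$ on the $\mathcal L_0$-orthogonal complement of $w$. Decomposing $\phi$ into $\mathcal L_0$-orthogonal parts along $w$, $\phi_1$ and the rest, we get
$$\int H\phi=\langle\mathcal L_0\phi,\phi\rangle\ge p^2(p-1)B\Big(-1+\frac{3(\Theta-1)^2}{\Theta+3}\Big).$$
Also $\int f'''(w)\psi^4=p(p-1)(p-2)B\Theta$. Therefore
$$Q(\psi)\ge\frac{2p(p-1)B\Theta}{\Theta+3}\big[(5p-1)\Theta-3(3p+1)\big]. \tag{2.3}$$

Let $\varphi_0,\dots,\varphi_m$ be an $\mathbb E$-orthonormal basis of $w^{-1}\ker\mathcal L_0$. The function
$$\textstyle\sum\varphi_i^2=c_1(Z/w)^2+c_2(w'/w)^2,\qquad c_1,c_2>0,$$
is not constant. Indeed $Z/w$ decays exponentially, while $1+w'/w$ is not integrable at infinity for $N\ge2$. So the average of $\Theta$ over the unit sphere of this space is
$$\frac{3\,\mathbb E\big[(\sum\varphi_i^2)^2\big]}{(m+1)(m+3)}>\frac{3(m+1)}{m+3}\ge\frac{3(3p+1)}{5p-1}.$$
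The last inequality is equivalent to $p\ge p_S$. By (2.3), $Q(\psi)>0$ for some $\psi$.

*Proof for $p<p_S$.* Suppose $T\equiv T_0$. We use analytic global bifurcation [6, Theorems 9.1.1 and 9.2.2], in the following form. Consider an analytic equation of the type identity minus compact, and a Crandall–Rabinowitz half-branch on which the bifurcation parameter is nonconstant. This half-branch continues to a curve with a local analytic parametrization at every point. The curve is a closed loop, or it leaves every closed bounded subset of the domain of the equation. The loop is excluded if there is a closed cone such that:

- the half-branch lies in the cone;
- lying in the cone is an open condition among nontrivial solutions;
- along the trivial line, the only kernel elements in the cone are the nonnegative multiples of the bifurcation direction at the given bifurcation point.

As parameter we take $\mu=\log(T/T_0)+(D(0,0)-w(0))^2$, which is nonconstant on the branch. As cone for $D-w$ we take the functions nonincreasing in $\theta\in[0,\frac12]$. The kernels along the trivial line are spanned by $Z\cos2\pi l\theta$ at $T=lT_0$, so the third condition holds.

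For a nontrivial solution, $D_\theta\not\equiv0$ by uniqueness of $w$. It lies in the Dirichlet kernel of the linearization on $(0,\frac12)\times\mathbb R^N$. It has one sign exactly when $0$ is the lowest eigenvalue there. The lowest eigenvalue is simple and isolated, and it equals $0$ at $(T_0,w)$. This gives the first two conditions. The same argument for $D_{z_1}$ on $\{z_1>0\}$ shows that $D$ decreases in $|z|$ along the whole curve.

By analyticity, $T\equiv T_0$ on the whole curve. Hence the energy is constant on it, and the solutions are bounded in $H^1\cap L^{p+1}$. Since $p<p_S$, they are bounded in $C^1$. By monotonicity they decay uniformly in $z$.

The maximum principle now gives $D\le C_\eta e^{-\eta|z|}$ for every $\eta<1$, so $D=G_{T_0}(D^p)\le Cw$. Since $\max D\ge1$, Harnack's inequality gives $D^p\ge c_0$ on $|z|\le1$, and so $D\ge c_0'w$. The curve thus stays in a closed bounded subset of $\mathbb R\times\mathcal O$, a contradiction. ∎

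Fix $J_0>0$ so small that $T'\ne0$ and $h>0$ on $(0,J_0)$, and so that the next lemma holds. On $\mathcal I=T((0,J_0))$ we also regard $D$, $J$ and $e$ as functions of $T$, taking $a>0$. Then $e'(T)=h>0$ and $e''(T)\neq0$.

**Lemma 4 (no resonance).** For $T\in\mathcal I$, every bounded solution of $-\Delta\phi+\phi=pD^{p-1}\phi$ on $\mathbb R^m$ is a linear combination of $D_t,D_{z_1},\dots,D_{z_N}$.

*Proof.* By the maximum principle, bounded solutions decay exponentially in $z$, uniformly in $t$. Fix a small $\eta>0$. Let $\mathcal W$ be the space of solutions with
$$\|\phi\|_*=\sup_te^{-\eta|t|}\|\phi(t,\cdot)\|_{L^2}<\infty .$$
Write the equation as $-\phi_{tt}+L\phi=b\phi$, where $\|b\|_\infty=O(a)$. Let $\pi$ be the projection onto $\operatorname{span}\{Z,\partial_iw\}$.

Suppose $\pi\phi(0)=\pi\phi_t(0)=0$. Variation of constants gives $\|\pi\phi\|_*\le C\|b\phi\|_*$. The Green kernel $e^{-|t|\sqrt L}/(2\sqrt L)$ gives the same bound for $(1-\pi)\phi$. So $\phi=0$ if $a$ is small. Hence $\dim\mathcal W\le2N+2$.

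The space $\mathcal W$ contains the $N+1$ translation fields. It also contains the $N$ rotation fields $tD_{z_i}-z_iD_t$, and the field
$$\partial_T\big[D_T(t/T,z)\big]=-tD_t/T+\text{bounded}.$$
No nontrivial combination of these last $N+1$ fields is bounded. So the $2N+2$ fields form a basis of $\mathcal W$, and the lemma follows. ∎

## 3. The string functional

For small $\iota\ge0$, let
$$\ell_\iota(\Gamma)=\int_\Gamma V^\sigma h(\iota V^{-\kappa})\,d\ell_g .$$
This is the length in a metric $g_\iota$ on $\Sigma$, and $g_0=h(0)^2\hat g$.

Fix $\nu>0$. An embedded loop $\gamma:\mathbb T\to\Sigma$ is **admissible** if $T_\gamma:=\sqrt{V(\gamma)}\,|\dot\gamma|/\nu$ takes values in $\mathcal I$. For such loops put
$$\mathcal E(\gamma)=\nu\int_0^1V^\kappa e(T_\gamma)\,ds,\qquad\iota_\gamma=V^\kappa J(T_\gamma).$$
Vector fields along loops are tangent to $\Sigma$, and $(\zeta,\zeta')=\int_0^1g(\zeta,\zeta')\,ds$. Let $\mathcal E'(\gamma)$ be the gradient for this product, and let $A_\gamma$ be its covariant linearization. This is a symmetric second-order system. Its leading coefficient is invertible because $e'\ne0$ and $e''\neq0$.

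By (2.2),
$$\nu V^\kappa e(T_\gamma)=V^\sigma h(\iota V^{-\kappa})|\dot\gamma|+\nu\iota\quad\text{at }\iota=\iota_\gamma(s), \tag{3.1}$$
and the right side is stationary in $\iota$ there. Hence the normal part of $\mathcal E'(\gamma)(s)$ is the gradient of $\ell_\iota$ with $\iota=\iota_\gamma(s)$. The tangential part is given by
$$g(\mathcal E'(\gamma),\dot\gamma)=\nu\,\tfrac{d}{ds}\iota_\gamma . \tag{3.2}$$
So $\gamma$ is critical exactly when $\iota_\gamma$ is a constant $\iota$ and the image of $\gamma$ is a geodesic of $g_\iota$. Conversely, for small $\iota>0$, a simple closed geodesic $\Gamma$ of $g_\iota$ has such a parametrization exactly when
$$\nu=\int_\Gamma\frac{\sqrt V}{T(\iota V^{-\kappa})}\,d\ell_g=-\partial_\iota\ell_\iota(\Gamma).$$

A nondegenerate closed geodesic $\Gamma$ of $\hat g$ continues to geodesics $\Gamma_\iota$ of $g_\iota$. Put $\ell(\iota)=\ell_\iota(\Gamma_\iota)$. The **twist condition** is
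$$\ell^{(l)}(0)\ne0\quad\text{for some }l\ge2. \tag{3.3}$$

**Lemma 5.** Condition (3.3) holds if $V$ is constant, if $p=p_S$, or if $p>p_S$ and $\Gamma$ is stable. In general it is open, and it holds after an arbitrarily small change of $V$ alone or of $g$ alone.

*Proof.* Openness is clear. Let $\beta=V^{-\kappa}$. Let $b$ be its normal gradient along $\Gamma$ and $\mathcal J$ the Jacobi operator, both for $\hat g$.

If $b=0$, then $\Gamma_\iota=\Gamma$ and $\ell^{(l)}(0)=h^{(l)}(0)\int_\Gamma\beta^l\,d\ell_{\hat g}$. Theorem 3 and (2.2) give (3.3). This covers constant $V$, and also $p=p_S$, where $\kappa=0$.

In general, the second variation gives
$$\ell''(0)=h''(0)\int_\Gamma\beta^2\,d\ell_{\hat g}-\frac{h'(0)^2}{h(0)}\langle\mathcal J^{-1}b,b\rangle .$$
If $p\ge p_S$, then $h''(0)<0$ by Theorem 3. So $\ell''(0)<0$ when $\mathcal J>0$.

Finally suppose $b\neq0$. Multiply $\hat g$ near $\Gamma$ by $\exp(t\,d_{\hat g}(\cdot,\Gamma)^2)$, by changing either $V$ or $g$. This preserves $\Gamma$, $\beta|_\Gamma$ and $b$, and replaces $\mathcal J$ by $\mathcal J+t$. The function $\langle(\mathcal J+t)^{-1}b,b\rangle$ is strictly decreasing near $t=0$. Hence $\ell''(0)\ne0$ for small $t\ne0$. ∎

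**Lemma 6.** Let $K$ be a compact set of admissible critical points of $\mathcal E$. There are a finite-dimensional manifold $\mathcal X\supset K$ of smooth admissible loops, and a smooth bundle of finite-dimensional spaces $E_x$ of smooth fields along $x\in\mathcal X$, with the following properties.

1. $\mathcal E'(x)\in E_x$, and $\iota_x$ is constant.
2. The map $(\zeta,c)\mapsto A_x\zeta-c$, for $\zeta\perp E_x$ and $c\in E_x$, is an isomorphism from $C^{l+2}$ to $C^l$ and from $W^{l+2,1}$ to $W^{l,1}$, for every $l\ge0$.
3. The pairing $(\cdot,\cdot)$ between $T_x\mathcal X$ and $E_x$ is nondegenerate.

If $K=\{\gamma(\cdot+s_0):s_0\in\mathbb T\}$ and $\ker A_\gamma=\mathbb R\dot\gamma$, one can take $\mathcal X=K$ and $E_x=\mathbb R\dot x$.

*Proof.* The last assertion is immediate. In general, cut $\mathbb T$ into $n$ equal intervals and choose a nonnegative bump function in each. For $\gamma$ near $K$, let $E_\gamma$ be spanned by $\dot\gamma$ and by the products of each bump with the parallel normal fields on its interval. A normal field $\eta\perp E_\gamma$ then satisfies
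$$\|\eta\|_{L^2}\le n^{-1}\|\nabla^\perp\eta\|_{L^2}. \tag{3.4}$$

Let $\gamma\in K$, $\zeta=a\dot\gamma+\eta\perp E_\gamma$ and $A_\gamma\zeta\in E_\gamma$. Since $A_\gamma\dot\gamma=0$, the field $A_\gamma\zeta$ is normal. By (3.2), the variation of $\iota_\gamma$ in the direction $\zeta$ is constant in $s$. This variation equals $V^\kappa T_\gamma J'(T_\gamma)\,a'+O(|\eta|)$. Since $J'$ has one sign and $\int a'=\int a|\dot\gamma|^2=0$, we get $\|a\|_{H^1}\le C\|\eta\|_{L^2}$. As $h>0$, it follows that
$$0=(A_\gamma\zeta,\eta)\ge c_0\|\nabla^\perp\eta\|_{L^2}^2-C\|\eta\|_{L^2}^2,$$
with constants independent of $n$. For large $n$, (3.4) forces $\zeta=0$. The map in (2) has Fredholm index zero, so (2) holds on $K$, and hence near $K$.

By the implicit function theorem, the $C^2$ loops near $K$ with $\mathcal E'(x)\in E_x$ form a manifold $\mathcal X$ of dimension $\dim E_x$. Bootstrapping the equation shows that they form a smooth family of smooth loops.

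Invariance under shifts of $s$ gives $(\mathcal E'(x),\dot x)=0$. So $\mathcal E'(x)$ is normal, and (3.2) gives (1). On $K$ we have $T_x\mathcal X=A_x^{-1}(E_x)$, so (2) implies (3) on $K$, and hence near $K$. ∎

The analytic core of the paper is the following statement, proved in §§5–7.

**Theorem 7.** Let $\mathcal X'\subset\mathcal X$ be open and relatively compact. For every sufficiently small $\varepsilon$ there is $\Phi_\varepsilon\in C^1(\mathcal X')$, with $\Phi_\varepsilon\to\mathcal E$ in $C^1(\mathcal X')$, having the following property. Each critical point $x$ of $\Phi_\varepsilon$ gives a positive solution $u$ and a loop $\gamma$, with $\gamma=x+o(1)$ in $C^2$ and
$$\sup_M\Big|u-V^{\frac1{p-1}}w\big(\sqrt V\,d(\cdot,\gamma)/\varepsilon\big)\Big|\le C\sqrt{\iota_x}+o(1).$$
The $o(1)$ terms are uniform in $x$, and $C$ depends only on $m,p,V$.

## 4. Proof of Theorem 1

We find arbitrarily small $\iota_0>0$, each with a number $\nu$ and a compact critical set $K$ on which $\iota_x=\iota_0$, such that:

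- the images of the loops in $K$ approach $\mathcal K$ as $\iota_0\to0$;
- given a neighbourhood of $K$ in $\mathcal X$, every function sufficiently $C^1$-close to $\mathcal E$ has a critical point in it.

This suffices. By Theorem 7, for each integer $i$ there is then $\varepsilon_i>0$ such that, for every $\varepsilon<\varepsilon_i$, some solution makes both quantities in (1.1) smaller than $1/i$. Arrange $\varepsilon_i\downarrow0$, and use this solution for $\varepsilon_{i+1}\le\varepsilon<\varepsilon_i$.

**Case (A).** Shortest noncontractible loops are simple, since a self-intersection would split off a shorter noncontractible loop. They form a compact set, and the minimizers of $\ell_\iota$ approach $\mathcal K$ as $\iota\to0$.

If $V$ is constant, take any small $\iota_0$, the corresponding $\nu$, and the set $K$ of constant-speed minimizers. Loops in $\mathcal X$ have constant speed, so $\mathcal E|_{\mathcal X}$ is a strictly increasing function of length.

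If $p\ge p_S$, then $h$ is strictly concave by Theorem 3 and (2.2). So the minimal length $\ell(\iota)=\min\ell_\iota$ is concave. Let $\iota_0$ be a point where it is differentiable, and put $\nu=-\ell'(\iota_0)$. Every minimizer of $\ell_{\iota_0}$ satisfies $\partial_\iota\ell_\iota=-\nu$ at $\iota_0$, so it has critical parametrizations. Let $K$ be the set of all of them. By (3.1) and concavity, every admissible noncontractible loop satisfies
$$\mathcal E(\gamma)\ge\ell_{\iota_0}(\gamma)+\nu\iota_0\ge\ell(\iota_0)+\nu\iota_0 ,$$
with equality throughout exactly on $K$.

In both cases $K$ is the compact set of minimum points of $\mathcal E$ in a neighbourhood of $K$ in $\mathcal X$. A local minimum therefore persists under small perturbations.

**Case (C).** By (3.3), $\ell''(\iota_0)\neq0$ for small $\iota_0>0$. Put $\nu=-\ell'(\iota_0)$, and let $\gamma$ be a critical parametrization of $\Gamma_{\iota_0}$.

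Suppose $A_\gamma\zeta=0$. By (3.2), the variation $\delta\iota$ of $\iota_\gamma$ is constant. By nondegeneracy, the normal part of $\zeta$ is $\delta\iota\,\partial_\iota\Gamma_\iota$. Linearizing the identity
$$\nu=\int_0^1\frac{\sqrt V|\dot\gamma|}{T(\iota_\gamma V^{-\kappa})}\,ds$$
gives $\ell''(\iota_0)\,\delta\iota=0$. So $\delta\iota=0$, and $\zeta=a\dot\gamma$ with $a'=0$. By Lemma 6 we may take $\mathcal X=K$ to be a circle. Every $C^1$ function on a circle has a critical point.

**Case (B).** Write $\operatorname{len}$ for length. Embedded loops bisecting the area have length at least some $c_0>0$. Consider paths of embedded loops whose end loops have length less than $c_0/2$. We require the first loop to have less than half of the area on its left, and the last to have more than half. Let $\ell_*\ge c_0$ be the infimum, over such paths, of the maximal length.

We use Grayson's curve shortening flow [14] in the form of [12, Theorem 1.1(iv)]. For every $\eta>0$ and all sufficiently small $\delta>0$, a path with lengths below $\ell_*+\delta$ can be deformed, without increasing lengths, so that its loops of length at least $\ell_*-\delta$ have curvature less than $\eta$ in absolute value.

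On an orientable surface, a closed geodesic that is a $C^1$ limit of embedded loops is simple. Hence the set $K$ of constant-speed simple closed geodesics of length $\ell_*$ is compact and nonempty. Moreover, the loops just described lie in any prescribed $C^2$-neighbourhood of $K$, once they are parametrized with constant speed and $\eta,\delta$ are small.

Take any small $\iota_0$, with the corresponding $\nu$ and $\mathcal X$. On $\mathcal X$, $\mathcal E$ is a function of $\operatorname{len}$ with positive derivative. So it suffices to treat perturbations $\Lambda$ of $\operatorname{len}$. Fix small neighbourhoods $K\subset\mathcal X_1\Subset\mathcal X_2\Subset\mathcal X$.

By Lemma 6(3), every loop near $K$ is uniquely $\exp_x\zeta$ with $x\in\mathcal X_1$ and $\zeta\perp E_x$ small. Consider the Dirichlet energy of $\exp_x(t\zeta)$ as a function of $t\in[0,1]$. Its derivative at $0$ vanishes, because $\nabla_s\dot x\in E_x$. It is convex by (3.4), if $n$ is large and the loop is close to $K$. Hence, if $\exp_x\zeta$ has constant speed, none of the loops $\exp_x(t\zeta)$ is longer than it.

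Apply this homotopy with a cutoff depending on length. For all small $\delta$ we obtain a path with $\operatorname{len}<\ell_*+\delta$ whose loops of length at least $\ell_*-\delta/2$ lie in $\mathcal X_1$.

By Lemma 6(1) and (3), critical points of $\operatorname{len}|_{\mathcal X}$ are geodesics. So $|d\operatorname{len}|$ is bounded below on the part of $\overline{\mathcal X_2}\setminus\mathcal X_1$ where $\operatorname{len}$ is near $\ell_*$.

Fix a small $\delta$. Suppose $\|\Lambda-\operatorname{len}\|_{C^1}<\delta/20$ and $\Lambda$ has no critical point in $\overline{\mathcal X_2}$. A pseudo-gradient flow of $\Lambda$ then carries $\mathcal X_1\cap\{\operatorname{len}<\ell_*+\delta\}$ into $\{\Lambda\le\ell_*-\delta\}$ in bounded time. It does not leave $\mathcal X_2$, since crossing $\mathcal X_2\setminus\mathcal X_1$ lowers $\Lambda$ by a fixed amount.

Run this flow fully on loops of length at least $\ell_*-\delta/4$, and not at all on loops of length at most $\ell_*-\delta/2$, interpolating in between. The resulting path has maximal length below $\ell_*$, a contradiction. ∎

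*Proof of Corollary 2.* A boundary component in $\mathbb R^2$ or $\mathbb R^3$ falls under (A) or (B), which gives part 1. Part 2 is (A); its last sentence uses the Poincaré conjecture, proved by Perelman.

For part 3, closed geodesics exist by the Lyusternik–Fet theorem. For a dense set of metrics $\hat g$ one of them is simple and nondegenerate [3, 23], and this property is open. Apply Lemma 5 and (C). ∎

## 5. Approximate solutions

In (KG), let $v=\Psi(u)$ be the solution of the second equation; it satisfies $0\le v\le1/q$. Put
$$\mathsf M(u)=\omega^2q\Psi(u)(2-q\Psi(u))u .$$
In (S) and (N) put $\omega=0$ and $\mathsf M=0$. We must solve
$$S(u):=-\varepsilon^2\Delta u+Vu-f(u)+\mathsf M(u)=0 .$$
By the Benci–Fortunato reduction [5, 11, 7], $S$ is the $L^2$ gradient of
$$I(u)=\int_M\Big(\tfrac{\varepsilon^2}2|\nabla u|^2+\tfrac V2u^2-\tfrac{u_+^{p+1}}{p+1}+\tfrac{\omega^2q}2\Psi(u)u^2\Big).$$
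In (N) we double all integrals over $\Omega$ and over half-spaces, so that the same formulas hold in all three problems.

### 5.1 Two-scale functions

The number of cells is
$$j=\lceil\nu/\varepsilon\rceil=\nu/\varepsilon+\vartheta,\qquad0\le\vartheta<1 .$$
All estimates will be uniform in $\vartheta$. This is why no value of $\varepsilon$ is excluded.

A **bounded family** is a family of loops $\gamma$, depending on $\varepsilon$ and on finitely many parameters $x$, with two properties. It stays in a small fixed $C^2$-neighbourhood of $\overline{\mathcal X'}$, and all its $(s,x)$-derivatives are bounded independently of $\varepsilon$. For fields along such a family, $O(\varepsilon^l)$ includes all $(s,x)$-derivatives.

For $y$ normal to $\gamma$ at $s$ with $|y|<4r$, where $r$ is small and fixed, put
$$F(s,y)=\exp_{\gamma(s)}\big(V(\gamma(s))^{-1/2}y\big).$$
In (N), $y=(y',y_N)$ ranges over a half-space. There $F(s,y)$ is obtained by following the inner normal from $\exp^\Sigma_{\gamma(s)}y'$ for distance $y_N$, so the Neumann condition reads $\partial_{y_N}u=0$.

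Let $\chi$ be a radial cutoff, equal to $1$ for $|y|\le r$ and to $0$ for $|y|\ge3r/2$. Let $\rho=e^{-|y|/2\varepsilon}$ in the tube and $\rho=0$ outside it.

Let $\mathcal S$ be the class of families $U(s,\theta,z;x,\varepsilon)$, with $\theta\in\mathbb T$ and $z$ normal at $s$, whose derivatives of all orders in $(s,\theta,z,x)$ are $O(e^{-\eta|z|})$ for every $\eta<1$, uniformly in $\varepsilon$. Derivatives are taken in local orthonormal frames. Such a $U$ defines a function on $M$ by
$$[U](F(s,y))=\chi(y)\,U(s,js,y/\varepsilon).$$

The leading profile is $U_0=V(\gamma(s))^{1/(p-1)}D_{T_\gamma(s)}(\theta,z)$. Since $U_0\asymp w$, the product of $f^{(l)}(U_0)$ with $l$ elements of $\mathcal S$ lies in $\mathcal S$.

Write $-\varepsilon^2\Delta+V$ in the coordinates $(s,y)$, and substitute
$$y=\varepsilon z,\qquad\varepsilon\partial_y\to\partial_z,\qquad\varepsilon\partial_s\to\nu\partial_\theta+\varepsilon(\vartheta\partial_\theta+\partial_s).$$
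This gives an operator $P'$, whose value at $\varepsilon=0$ is
$$P_0=V(\gamma(s))\big(1-T_\gamma^{-2}\partial_\theta^2-\Delta_z\big).$$
Put $P=P_0+\chi(\varepsilon z/2)(P'-P_0)$. Then $P-P_0$ maps $\mathcal S$ to $\varepsilon\mathcal S$.

The cell operator $\mathbf L=P_0-f'(U_0)$, with the Neumann condition in (N), is self-adjoint for
$$\langle U,U'\rangle_s=|\dot\gamma|V^{-N/2}\iint UU'\,d\theta\,dz .$$
By Lemma 4, with even reflection in (N), its kernel consists of the translation modes
$$W\zeta=-(\nu a\,\partial_\theta+\sqrt V\,\eta\cdot\nabla_z)U_0,\qquad\zeta=a\dot\gamma+\eta\in T_{\gamma(s)}\Sigma .$$
Define $Yc\in\ker\mathbf L$ by $\langle Yc,W\zeta\rangle_s=g(c,\zeta)$. Let $\Pi$ be the orthogonal projection onto $\ker\mathbf L$.

The kernel has constant dimension, so $\mathbf L^{-1}(1-\Pi)$ depends smoothly on $(s,x)$. This operator preserves $\mathcal S$, by elliptic estimates and the maximum principle, because $f'(U_0)\to0$ as $|z|\to\infty$.

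The chain rule, and integration cell by cell, give
$$\varepsilon\partial_x[U]=[W\partial_x\gamma]+O(\varepsilon\rho)\qquad(U\in U_0+\varepsilon\mathcal S), \tag{5.1}$$
$$\varepsilon^{-N}\int_M[Yc]\,[W\zeta]=(c,\zeta)+O\big(\varepsilon\|c\|_{C^1}\|\zeta\|_{W^{1,1}}\big). \tag{5.2}$$

### 5.2 The Proca field

Here $m\ge3$. A pseudodifferential operator of order $-2$ on $M$ has a kernel that is $O(d^{2-m})$, with gradient $O(d^{1-m})$. Integrating first along $\gamma$ and then in the normal directions, we find
$$\int_Md^{2-m}\rho\le C\varepsilon^2|\log\varepsilon|\le C\varepsilon^{3/2},\qquad\int_Md^{1-m}\rho\le C\varepsilon^N(\varepsilon+|y|)^{1-N}. \tag{5.3}$$
In the first bound, $d$ is the distance from any point of $M$. In the second, it is the distance from $F(s,y)$.

Let $[U]_\varphi$ be defined like $[U]$, but with phase $js+\varphi$. Put
$$\mathbf v(s,\theta,z)=\chi(\varepsilon z/2)\,\Psi([U]_{\theta-js})(F(s,\varepsilon z)),\qquad\mathbf M(U)=\omega^2q\mathbf v(2-q\mathbf v)U .$$
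Then $[\mathbf M(U)]=\mathsf M([U])$ exactly.

**Lemma 8.** If $U\in\mathcal S$, then $\mathbf M(U)\in\varepsilon^{3/2}\mathcal S$. If also $U'-U\in\varepsilon^l\mathcal S$ with $l\geq0$, then $\mathbf M(U')-\mathbf M(U)\in\varepsilon^{l+3/2}\mathcal S$.

*Proof.* Let $u=[U]_\varphi$ and $v=\Psi(u)$, so that $v=(1-\Delta)^{-1}\big(qu^2(1-qv)\big)$. Consider the following derivations:

- $\partial_\varphi$;
- $X-j\partial_\varphi$, where $X$ is the lift of $\partial_s$ by the normal connection;
- $\partial_{x_i}+X_i$, where $X_i$ is the velocity of $F$ with respect to $x_i$, at fixed $s$ and parallel $y$;
- $\varepsilon X'$, where $X'$ is any uniformly smooth vector field.

The fields $X$ and $X_i$ are cut off beyond $|y|=3r$.

Any product of these derivations maps $u$ to $O(\rho)$. Their iterated commutators with $(1-\Delta)^{-1}$ form bounded families of operators of order $-2$, since $j\partial_\varphi$ commutes with operators on $M$.

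Apply such a product to the equation for $v$. By (5.3) and induction on the number of factors, the result is $O(\varepsilon^{3/2})$. The term in which all derivations fall on $v$ on the right side carries a factor $O(\varepsilon^{3/2})$, and is absorbed.

These derivations generate $\partial_s,\partial_\theta,\partial_z,\partial_x$, with coefficients polynomially bounded in $z$. This proves the first claim. For the second, apply the first to the family $U+t\varepsilon^{-l}(U'-U)$, with extra parameter $t$, and integrate over $0\le t\le\varepsilon^l$. ∎

### 5.3 Expansion to high order

Fix an integer $k>N+p+10$ with $(k-2)\min(1,p-1)>2$. Put
$$\mathbf S(U)=PU-\sum_{l\le k}\frac{f^{(l)}(U_0)}{l!}(U-U_0)^l+\mathbf M(U).$$
For $a>0$ and all real $t$, the remainder in the Taylor expansion of $f(a+t)$ to order $k$ is $O(a^{p-k-1}|t|^{k+1})$. The analogous bound holds for $f'$. Hence, for $U\in U_0+\varepsilon\mathcal S$,
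$$S([U])=[\mathbf S(U)]+O(\varepsilon^k\rho), \tag{5.4}$$
and the error satisfies the same bound after applying $\varepsilon\nabla$.

**Lemma 9.** One can assign to each loop $\gamma$ a profile $U_\gamma$ and a field $\mathcal N_\varepsilon(\gamma)$ so that, for every bounded family,
$$U_\gamma=U_0+\varepsilon U_1+\varepsilon^{3/2}U_2,\qquad U_1,U_2\in\mathcal S,$$
$$\mathbf S(U_\gamma)\in\varepsilon Y\mathcal N_\varepsilon(\gamma)+\varepsilon^k\mathcal S,\qquad\mathcal N_\varepsilon(\gamma)=\mathcal E'(\gamma)+O(\varepsilon^{1/2}).$$
The profile $U_1$ at $s$ is a smooth function of $\vartheta$ and the 2-jet of $\gamma$ at $s$. In (N), all profiles satisfy the Neumann condition.

*Proof.* We have $PU_0-f(U_0)\in\varepsilon S_1+\varepsilon^2\mathcal S$, where $S_1$ depends only on $\vartheta$ and the 2-jet of $\gamma$. We claim that
$$\Pi S_1=Y\mathcal E'(\gamma). \tag{5.5}$$

Take a fixed smooth variation $\gamma_t$ with velocity $\zeta$, and let $I_0$ be $I$ without the term containing $\Psi$. Integrating in $z$ gives
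$$\varepsilon^{-N}I_0([U_0])=\int_0^1H(s,js,t)\,ds+O(\varepsilon)$$
in $C^1$ with respect to $t$. Here $H$ is smooth and its $\theta$-mean is $\nu V^\kappa e(T_{\gamma_t})$. So the $t$-derivative tends to $(\mathcal E'(\gamma),\zeta)$ as $\varepsilon\to0$ with $\vartheta$ fixed. By (5.1), the same derivative tends to $\int\langle S_1,W\zeta\rangle_s\,ds$. This proves (5.5).

Put $U_1=-\mathbf L^{-1}(1-\Pi)S_1$. By Lemma 8,
$$\mathbf S(U_0+\varepsilon U_1)\in\varepsilon Y\mathcal E'(\gamma)+\varepsilon^{3/2}\mathcal S .$$
For $U\in U_0+\varepsilon\mathcal S$ and $\tilde U\in\varepsilon^l\mathcal S$ with $l\ge1$, we have
$$\mathbf S(U+\tilde U)-\mathbf S(U)-\mathbf L\tilde U\in\varepsilon^{l+1}\mathcal S .$$
Hence each replacement of $U$ by $U-\mathbf L^{-1}(1-\Pi)\mathbf S(U)$ gains a factor $\varepsilon$ in $(1-\Pi)\mathbf S(U)$. Let $U_\gamma$ be the result of $k$ replacements, and define $\mathcal N_\varepsilon(\gamma)$ by $\Pi\mathbf S(U_\gamma)=\varepsilon Y\mathcal N_\varepsilon(\gamma)$. ∎

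We now correct the loops. Fields along nearby loops are identified by parallel transport. We claim that there are a bounded family $\gamma_x=\exp_x\xi_x$, for $x\in\mathcal X'$, and $c_x\in E_x$, such that
$$\xi_x=O(\varepsilon^{1/2}),\qquad c_x=\mathcal E'(x)+O(\varepsilon^{1/2}),\qquad\mathcal N_\varepsilon(\gamma_x)=c_x+O(\varepsilon^k). \tag{5.6}$$

Start with $\xi=0$ and $c=\mathcal E'(x)$. Suppose the defect $\mathcal N_\varepsilon-c$ is $O(\varepsilon^l)$, with $l\ge\frac12$. By Lemma 6(2), choose increments $\delta\xi,\delta c=O(\varepsilon^l)$ such that $A_x\delta\xi-\delta c$ cancels it. Lemma 9, applied to the family $\exp_x(\xi+t\varepsilon^{-l}\delta\xi)$, shows that $\mathcal N_\varepsilon-\mathcal E'$ changes by $O(\varepsilon^{l+1/2})$. So the new defect is $O(\varepsilon^{l+1/2})$, and finitely many steps give (5.6).

Put $u_x=[U_{\gamma_x}]$. By (5.4),
$$S(u_x)=\varepsilon[Yc_x]+O(\varepsilon^k\rho), \tag{5.7}$$
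with the same error bound after applying $\varepsilon\nabla$.

## 6. The linear estimate

Throughout this section, $|c_x|\le3\varepsilon^2$. Write $\gamma=\gamma_x$, $u=u_x$ and $\mathcal L=S'(u)$. For a field $\zeta$ put
$$|\zeta|_l(s)=\sum_{i\le l}|\nabla^i\zeta(s)|,\qquad\|\zeta\|_l=\int_0^1|\zeta|_l\,ds .$$

The next lemma converts fields along $\gamma$ into test functions on $M$. Its explicit dependence on the derivatives of $\zeta$ lets us use it down to the scale of a few cells.

**Lemma 10.** For each smooth $\zeta$ there is $\psi$, supported in the tube and satisfying the boundary condition, such that
$$|\psi-[W\zeta]|\le C\varepsilon|\zeta|_2\,\rho,$$
$$\varepsilon^{-N-2}\big\|\mathcal L\psi-\varepsilon^2[YA_x\zeta]\big\|_{L^1(M)}\le C\big(\varepsilon^{1/2}\|\zeta\|_2+\varepsilon\|\zeta\|_3+\varepsilon^2\|\zeta\|_4\big).$$

*Proof.* Let $\gamma_t=\exp_\gamma(t\zeta)$. Identify its normal spaces with those of $\gamma$ by isometries depending smoothly and pointwise on $(t\zeta,t\nabla\zeta)$. Let $F_t$ be the corresponding tube maps, and let $X$ be their velocity at $t=0$. Then $X=\zeta$ on $\gamma$, $|X|\le C|\zeta|_1$ and $|\nabla X|\le C|\zeta|_2$.

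Put $U^t=U_0^t+\varepsilon U_1^t+\varepsilon^{3/2}U_2$, where $U_0^t$ and $U_1^t$ belong to $\gamma_t$, while $U_2$ is frozen. Let $u^t=[U^t]$, formed with $F_t$. Define
$$\psi=\varepsilon\,\partial_tu^t|_{t=0}=\varepsilon[\partial_tU^t]-\varepsilon Xu .$$
The first estimate follows. Moreover,
$$\mathcal L\psi=\varepsilon\,\partial_t\big(S(u^t)\circ F_t\big)\big|_{t=0}\circ F^{-1}-\varepsilon XS(u). \tag{6.1}$$
By (5.7) and $|c_x|\le3\varepsilon^2$, the last term is $O(\varepsilon^3|\zeta|_1\rho)$.

*Local terms.* The region $|y|\ge r$ contributes $O(e^{-c_0/\varepsilon}|\zeta|_4\rho)$. On $|y|\le r$, the local part of $S(u^t)\circ F_t$ is, omitting the index $t$,
$$\varepsilon Y\mathcal E'(\gamma_t)+\big\{(P-P_0)U_0-\varepsilon S_1\big\}+\varepsilon(P-P_0)U_1+\varepsilon^{3/2}PU_2-\big\{f(U)-f(U_0)-\varepsilon f'(U_0)U_1\big\}.$$

In the tube,
$$\varepsilon^2\Delta=G^{ab}(\varepsilon\partial_a)(\varepsilon\partial_b)+\varepsilon B^a(\varepsilon\partial_a).$$
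The $G^{ab}$ depend on the 2-jet of $t\zeta$, and the $B^a$ on its 3-jet. The profiles $U_0$ and $U_1$ depend on the 1-jet and the 2-jet respectively. Each slow derivative $\partial_s$ carries a factor $\varepsilon$. So the $t$-derivatives of the last four terms are bounded by $C\rho$ times
$$\varepsilon^2|\zeta|_3,\qquad\varepsilon^2|\zeta|_3+\varepsilon^3|\zeta|_4,\qquad\varepsilon^{3/2}|\zeta|_2+\varepsilon^{5/2}|\zeta|_3,\qquad\varepsilon^{3/2}|\zeta|_2,$$
respectively. The last bound uses the Taylor estimate for $f'$.

By (5.6), $\mathcal E'(\gamma)=O(\varepsilon^{1/2})$. So the $t$-derivative of the first term is $\varepsilon YA_x\zeta+O(\varepsilon^{3/2}|\zeta|_2\rho)$. Multiplying by $\varepsilon$ and integrating gives the required bound for the local terms.

*The Proca term.* Cut off $X$ outside the support of $u$. Let $v=\Psi(u)$. Let $\dot u$ and $\dot v$ be the derivatives at $t=0$ of $u^t$ and $\Psi(u^t)$, pulled back by the flow of $X$. Then $|\dot u|\le C|\zeta|_2\rho$. The contribution to (6.1) is at most $C\varepsilon(v|\dot u|+\rho|\dot v|)$. Since $v=O(\varepsilon^{3/2})$, it remains to show that
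$$\int_M\rho|\dot v|\le C\varepsilon^{N+3/2}\|\zeta\|_2. \tag{6.2}$$

Differentiate the pulled-back weak equation for $v$. For every test function $\varphi$ this gives
$$\Big|\int_M\nabla\dot v\cdot\nabla\varphi+(1+q^2u^2)\dot v\varphi\Big|\le C\int_{\rm tube}|\zeta|_2\Big((v+|\nabla v|)(|\varphi|+|\nabla\varphi|)+\rho|\varphi|\Big).$$
Choose $\varphi$ with $(1+q^2u^2-\Delta)\varphi=\rho\operatorname{sgn}\dot v$. Both $(1-\Delta)v$ and $(1-\Delta)\varphi$ are $O(\rho)$, so (5.3) applies to both functions. Since $N\ge2$,
$$\int_{|y|<4r}\varepsilon^{2N}(\varepsilon+|y|)^{2-2N}dy\le C\varepsilon^{N+2}|\log\varepsilon| ,$$
and (6.2) follows. ∎

Let $\|\phi\|=\sup|\phi|/\varrho$, where $\varrho=1$ if $M$ is compact and $\varrho=\exp(-\sqrt{1+|\cdot|^2})$ on $\mathbb R^m$. By the maximum principle, $(-\varepsilon^2\Delta+V)^{-1}$ is uniformly bounded in this norm for small $\varepsilon$.

**Proposition 11.** For all small $\varepsilon$, all $x$ with $|c_x|\le3\varepsilon^2$, and all continuous $\mathsf r$ with $\|\mathsf r\|<\infty$, the problem
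$$\mathcal L\phi=\mathsf r+\varepsilon^2[Yb],\qquad b\in E_x,\qquad\int_M\phi\,[Yc]=0\ \text{ for all }c\in E_x$$
has a unique solution with $\|\phi\|<\infty$. It satisfies $\|\phi\|+|b|\le C\varepsilon^{-2}\|\mathsf r\|$.

*Proof.* After applying $(-\varepsilon^2\Delta+V)^{-1}$, the problem is Fredholm of index zero. So only the estimate is needed. Suppose it fails. Then along a sequence $\varepsilon\to0$ we have $\|\phi\|+|b|=1$ and $\|\mathsf r\|=o(\varepsilon^2)$.

*Step 1: local structure.* By (5.3), the Proca part of $\mathcal L\phi$ is $O(\varepsilon^{3/2})$. Rescale by $\varepsilon$ around any sequence of points of $\gamma$. A subsequence of $\phi$ converges locally uniformly to a bounded solution of $\mathbf L\phi=0$, with $\theta\in\mathbb R$. By Lemma 4, with reflection in (N), the limit is $W\xi_0$ for a constant vector $\xi_0$.

Let $\xi(s)$ be the vector for which $(W\xi(s))(s,js',z)$ is the best $L^2$ approximation to $\phi(F(s',\varepsilon z))$ on $|s'-s|\le1/j$, $|z|\le1$. Then $\xi$ is continuous and uniformly bounded. By the previous paragraph, for each fixed $R$,
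$$\sup_{|y|\le R\varepsilon}|\phi-[W\xi]|\to0,\qquad\sup_{|s-s'|\le R\varepsilon}|\xi(s)-\xi(s')|\to0. \tag{6.3}$$
Integrating cell by cell, we obtain, uniformly over all smooth fields $c$,
$$\varepsilon^{-N}\int_M\phi\,[Yc]=(\xi,c)+o(1)\|c\|_0+O(\varepsilon)\|c\|_1. \tag{6.4}$$
In particular $(\xi,c)=o(|c|)$ for $c\in E_x$.

*Step 2: duality.* The operator $\mathcal L$ is symmetric, so $\int\phi\,\mathcal L\psi=\int\psi\,\mathcal L\phi$. Take $\psi$ from Lemma 10, and use (5.2) and (6.4). Uniformly over all smooth $\zeta$,
$$|(\xi,A_x\zeta)-(b,\zeta)|\le o(1)\|\zeta\|_2+C\varepsilon\|\zeta\|_3+C\varepsilon^2\|\zeta\|_4. \tag{6.5}$$

Fix $R\ge1$, and let $s_0$ maximize $|\xi|$. Let $\mathsf d$ be a bump of integral one and width $R\varepsilon$ at $s_0$, times the parallel unit field in the direction of $\xi(s_0)$. By Lemma 6(2), we can solve $A_x\zeta-c=\mathsf d$ with $\zeta\perp E_x$ and $c\in E_x$, and
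$$|c|\le C,\qquad\|\zeta\|_{2+l}\le C(R\varepsilon)^{-l}\quad(l=0,1,2).$$
Then (6.3) and (6.5) give $|\xi(s_0)|\le o(1)+C/R$. Since $R$ is arbitrary, $\xi\to0$ uniformly. Taking $\zeta=b$ in (6.5) now gives $b\to0$.

By (6.3) and the decay of $u$, we have $\|f'(u)\phi\|\to0$. Hence $\|(-\varepsilon^2\Delta+V)\phi\|\to0$, and so $\|\phi\|\to0$. This is a contradiction. ∎

## 7. Proof of Theorem 7

Suppose $|c_x|<3\varepsilon^2$. On the ball $\|\phi\|\le\delta\le1$, the map $\phi\mapsto S(u_x+\phi)-S(u_x)-\mathcal L\phi$ has Lipschitz constant $O(\delta^{\min(1,p-1)})$.

By (5.7), Proposition 11 and the choice of $k$, the contraction principle gives $\phi_x$ and $\tilde c_x\in E_x$ with
$$S(u_x+\phi_x)=\varepsilon[Y\tilde c_x],\qquad\int_M\phi_x[Yc]=0\quad(c\in E_x),$$
$$\|\phi_x\|\le C\varepsilon^{k-2},\qquad|\tilde c_x-c_x|\le C\varepsilon^{k-1}.$$
Both are $C^1$ in $x$, by the implicit function theorem.

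Put $\Phi^0(x)=\varepsilon^{-N}I(u_x)$ on $\mathcal X'$, and $\Phi^1(x)=\varepsilon^{-N}I(u_x+\phi_x)$ where $|c_x|<3\varepsilon^2$. Then $|\Phi^1-\Phi^0|\le C\varepsilon^{k-2-N}$. For a unit vector $\zeta\in T_x\mathcal X$, formulas (5.1), (5.2), (5.6) and (5.7) give
$$d\Phi^0(\zeta)=(c_x,\zeta)+O\big(\varepsilon^{1/2}|c_x|+\varepsilon^{k-1}\big),\qquad d\Phi^1(\zeta)=(\tilde c_x,\zeta)+O\big(\varepsilon^{1/2}|\tilde c_x|\big). \tag{7.1}$$
In the second formula there is also a term $\varepsilon^{1-N}\int[Y\tilde c_x]\,\partial_\zeta\phi_x$. Differentiating the orthogonality relations moves the derivative off $\phi_x$, and shows that this term is $O(\|\phi_x\|\,|\tilde c_x|)$.

Let $\chi_0$ be a cutoff equal to $1$ on $[0,\frac32]$ and to $0$ on $[2,\infty)$. Define
$$\Phi_\varepsilon=\Phi^0+\chi_0(|c_x|/\varepsilon^2)\,(\Phi^1-\Phi^0).$$
The derivative of the cutoff contributes $O(\varepsilon^{k-4-N})$. By (7.1) and (5.6), $d\Phi_\varepsilon\to d\mathcal E$ uniformly. The energy computation in Lemma 9 gives $\Phi_\varepsilon\to\mathcal E$ uniformly.

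Where $|c_x|\ge\varepsilon^2$, we have $d\Phi_\varepsilon(\zeta)=(c_x,\zeta)+o(|c_x|)$. By Lemma 6(3), $\Phi_\varepsilon$ has no critical point there. So at a critical point $|c_x|<\varepsilon^2$, and $\Phi_\varepsilon=\Phi^1$ nearby. Then (7.1) and Lemma 6(3) force $\tilde c_x=0$. Thus $u=u_x+\phi_x$ solves $S(u)=0$.

Since $u\not\equiv0$ and $0\le\Psi(u)\le1/q$, the maximum principle gives $u>0$. In (KG) it also gives $v=\Psi(u)>0$. Finally,
$$u=[U_0]+O(\varepsilon),\qquad|D_T-w|\le C\sqrt{J(T)},$$
and $|y|=\sqrt V\,d(\cdot,\gamma)\,(1+O(|y|))$ in the tube. This gives the stated profile and completes the proof of Theorem 7, and with it that of Theorem 1. ∎

## References

1. T. Akahori, Y. Bahri, S. Ibrahim, H. Kikuchi, *Pitchfork bifurcation at line solitons for nonlinear Schrödinger equations on the product space ℝ×𝕋*, arXiv:2103.05887.
2. A. Ambrosetti, A. Malchiodi, W.-M. Ni, *Singularly perturbed elliptic equations with symmetry: existence of solutions concentrating on spheres, I*, Comm. Math. Phys. 235 (2003).
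3. D. V. Anosov, *On generic properties of closed geodesics*, Math. USSR Izv. 21 (1983).
4. W. Ao, H. Chan, J. Wei, *Boundary concentrations on segments*, arXiv:1506.00134.
5. V. Benci, D. Fortunato, *Solitary waves of the nonlinear Klein–Gordon equation coupled with the Maxwell equations*, Rev. Math. Phys. 14 (2002).
6. B. Buffoni, J. Toland, *Analytic Theory of Global Bifurcation*, Princeton University Press, 2003.
7. M. Clapp, M. Ghimenti, A. M. Micheletti, *Semiclassical states for a static supercritical Klein–Gordon–Maxwell–Proca system on a closed Riemannian manifold*, arXiv:1401.5406.
8. E. N. Dancer, *New solutions of equations on ℝⁿ*, Ann. Scuola Norm. Sup. Pisa 30 (2001).
9. M. del Pino, M. Kowalczyk, F. Pacard, J. Wei, *The Toda system and multiple-end solutions of autonomous planar elliptic problems*, Adv. Math. 224 (2010).
10. M. del Pino, M. Kowalczyk, J. Wei, *Concentration on curves for nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 60 (2007).
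11. O. Druet, E. Hebey, *Existence and a priori bounds for electrostatic Klein–Gordon–Maxwell systems in fully inhomogeneous spaces*, Commun. Contemp. Math. 12 (2010).
12. G. De Philippis, M. Marini, M. Mazzucchelli, S. Suhr, *Closed geodesics on reversible Finsler 2-spheres*, arXiv:2002.00415.
13. M. Ghimenti, A. M. Micheletti, A. Pistoia, *The role of the scalar curvature in some singularly perturbed coupled elliptic systems on Riemannian manifolds*, arXiv:1302.4734.
14. M. Grayson, *Shortening embedded curves*, Ann. of Math. 129 (1989).
15. M. K. Kwong, *Uniqueness of positive solutions of Δu−u+uᵖ=0 in ℝⁿ*, Arch. Rational Mech. Anal. 105 (1989).
16. C.-S. Lin, W.-M. Ni, *On the diffusion coefficient of a semilinear Neumann problem*, Lecture Notes in Math. 1340 (1988).
17. S. Ma, *Constant mean curvature surfaces of Delaunay type along a closed geodesic*, arXiv:1412.4240.
18. F. Mahmoudi, A. Malchiodi, *Concentration on minimal submanifolds for a singularly perturbed Neumann problem*, Adv. Math. 209 (2007).
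19. F. Mahmoudi, F. Subiabre Sánchez, W. Yao, *On the Ambrosetti–Malchiodi–Ni conjecture for general submanifolds*, arXiv:1405.6752.
20. A. Malchiodi, *Concentration at curves for a singularly perturbed Neumann problem in three-dimensional domains*, Geom. Funct. Anal. 15 (2005).
21. A. Malchiodi, M. Montenegro, *Boundary concentration phenomena for a singularly perturbed elliptic problem*, Comm. Pure Appl. Math. 55 (2002); *Multidimensional boundary layers for a singularly perturbed Neumann problem*, Duke Math. J. 124 (2004).
22. W.-M. Ni, *Diffusion, cross-diffusion, and their spike-layer steady states*, Notices Amer. Math. Soc. 45 (1998).
23. H.-B. Rademacher, *Simple closed geodesics in dimensions ≥ 3*, arXiv:2208.03044.
24. L. Wang, J. Wei, J. Yang, *On Ambrosetti–Malchiodi–Ni conjecture for general hypersurfaces*, Comm. Partial Differential Equations 36 (2011).
25. G. B. Whitham, *A general approach to linear and non-linear dispersive waves using a Lagrangian*, J. Fluid Mech. 22 (1965).
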